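# Rounding Fractional Matchings in General Graphs in NC

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic NC algorithm that takes a graph and a point $x$ of Edmonds' matching polytope, and returns a matching with at least $\sum_e x_e$ edges. In particular, every point of the perfect matching polytope can be rounded to a perfect matching. For bipartite graphs this goes back to [Goldberg, Plotkin, Shmoys, and Tardos, SICOMP'92]. For general graphs, the algorithm of [Anari and Vazirani, ITCS'20] needs an oracle for weighted matching problems on minors of the input. Ours needs only one feasible point.

As consequences, finding a perfect matching reduces in NC to approximately counting perfect matchings in the input graph and its single-edge deletions, and perfect matchings of $r$-graphs can be found in NC with $r$ part of the input. The main tool is a parallel procedure that moves a point along many even walks at once without violating any odd-cut constraint.

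## 1 Introduction

A matching in a graph $G=(V,E)$ is a set of edges with pairwise distinct endpoints. The *matching polytope* of $G$ is the convex hull of the incidence vectors of its matchings. If $x$ lies in this polytope, then some matching has at least $x(E)=\sum_e x_e$ edges. The *rounding problem* is to find one. We study it in the class NC, that is, in deterministic polylogarithmic time with polynomially many processors.

Matching has had randomized NC algorithms since the 1980s [KUW86, MVV87]. A standard plan for removing the randomness has two steps: compute a fractional solution, then round it. The first step is sometimes easy. In a sufficiently connected regular graph the uniform vector is feasible, and whenever perfect matchings can be counted, their edge marginals are feasible.

In bipartite graphs the second step is well understood. The polytope has only degree and nonnegativity constraints, so weight can be shifted around edge-disjoint cycles independently. This yields NC rounding [GPST92, Coh95] and an NC reduction from search to counting [KMV08]. Chatterjee, Ghosh, Gurjar, Raj, and Thierauf [CGGRT26] have now placed bipartite matching itself in NC.

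General graphs also have exponentially many odd-set constraints. Two shifts that are feasible separately can together violate one of them. This obstacle separated counting from search even in planar graphs, until the work of Anari and Vazirani [AV20a] and Sankowski [San18]. The algorithm of [AV20a], and its extension to general graphs [AV20b], avoids the obstacle by repeatedly optimizing new weight functions over the polytope. That requires much more than a feasible point, and it leaves the following question:

> *Is one point of Edmonds' polytope enough to find an equally large matching in NC?*

### 1.1 Our contribution

We show that it is.

**Theorem 1.1.** *There is a deterministic NC algorithm that, given a multigraph $G$ and a rational point $x$ of its matching polytope, outputs a matching of size at least $x(E)$. In particular, if $x$ lies in the perfect matching polytope, the output is a perfect matching.*

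To our knowledge, this is the first lossless NC rounding algorithm that applies to every point of the polytope. Table 1 compares it with earlier results.

| Reference | Graphs | What the algorithm must be given |
|---|---|---|
| [GPST92] | bipartite | one feasible point |
| [KMV08] | bipartite | counts of perfect matchings in subgraphs |
| [CGGRT26] | bipartite | nothing |
| [AV20a, San18] | planar | nothing |
| [AV20b] | general | an adaptive oracle for minimum weights in minors |
| **this work** | general | one feasible point |

*Table 1: Deterministic NC algorithms that find a perfect matching.*

**Consequences.** Let $\mathrm{pm}(G)$ be the number of perfect matchings of $G$, let $\nu(G)$ be its maximum matching size, and let $m=|E|$. An *$r$-graph* is an $r$-regular multigraph, $r\ge1$, in which at least $r$ edges leave every vertex set of odd size.

**Corollary 1.2.**

1. *Suppose $\mathrm{pm}(G)>0$. Given estimates of $\mathrm{pm}(G)$ and of $\mathrm{pm}(G-e)$ for all $e$, each with relative error at most $1/(10m)$, a perfect matching of $G$ can be found in NC.*
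2. *A perfect matching of an $r$-graph can be found in NC, with $r$ part of the input. This covers all $(r-1)$-edge-connected $r$-regular graphs of even order.*
3. *Maximum matchings of general graphs can be found in NC if and only if one can compute in NC a point $x$ of the matching polytope with $x(E)>\nu(G)-1$.*

Item 1 removes the bipartiteness assumption from the search-to-counting theorem of Kulkarni, Mahajan, and Varadarajan [KMV08].

Theorem 1.1 does not put general matching in NC, because the point $x$ must be supplied. It also makes no promise about edge weights. We have not tried to optimize the exponents, which are large.

### 1.2 Related work

Mahajan and Varadarajan [MV00] introduced the use of counting to find a point of the polytope and then walk to a vertex, for planar bipartite graphs. With quasi-polynomially many processors, matching is solvable in deterministic polylogarithmic time in bipartite [FGT16] and general graphs [ST17].

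We use [CGGRT26] as a black box to solve flow problems. From [AV20a, AV20b] we take the outer strategy: find disjoint even walks, block them by tight odd sets, uncross those sets by divide and conquer, and contract them. Section 3.3 describes the differences.

Our flow subroutine is a cut-matching game [KRV09]. It uses the entropy potential of [KKOV07] and the ball carving of [RG20]. Directed versions of the game appear in [Lou10, LTW24]. Counting projections of cuts by splitting off is an idea of [FHHP11].

### 1.3 Organization

Section 2 lists the tools we use, and Section 3 explains the main ideas. Section 4 gives the algorithm and states the guarantees of its subroutines, which are proved in Section 5. Section 6 bounds the depth and precision and proves Theorem 1.1 and Corollary 1.2.

## 2 Preliminaries

Graphs may have parallel edges. Loops created by contraction are deleted. For $X\subseteq V$, let $\delta(X)$ be the set of edges with exactly one end in $X$. We call $X$ *odd* if $|X|$ is odd. For a vector $z$ and a set $F$ of coordinates, $z(F)=\sum_{e\in F}z_e$.

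### 2.1 Polytopes and cuts

By Edmonds' theorem [Edm65], the perfect matching polytope consists of the $z\ge0$ with $z(\delta(v))=1$ for all vertices $v$ and $z(\delta(X))\ge1$ for all odd $X$. A *$V$-join* is an edge set in which every vertex has odd degree. It contains an edge of $\delta(X)$ for every odd $X$.

**Fact 2.1** ([EJ73]). *If $z\ge0$ and $z(\delta(X))\ge1$ for all odd $X$, then $z$ is coordinatewise at least a convex combination of $V$-joins.*

For capacities $x\in\mathbb Z_{\ge0}^E$, let $\lambda(u,v)$ be the minimum capacity of a cut separating $u$ and $v$.

**Fact 2.2.** *If $\lambda(u,v)\ge\lambda_0>0$ for all distinct $u,v\in K$, then the sets $X$ with $x(\delta(X))\le3\lambda_0$ have $O(|K|^6)$ distinct intersections with $K$.*

To see this, double all capacities, which makes the graph Eulerian. Splitting off [Lov76] removes the vertices outside $K$, preserves the connectivities within $K$, and increases no cut. A graph on $|K|$ vertices has $O(|K|^6)$ cuts within a factor three of the minimum [KS96].

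### 2.2 Parallel model

Throughout, $N$ is an upper bound on the length of the original input and on $|V|+|E|$. We may assume that $N$ exceeds any fixed constant. The words "polynomial", "polylogarithmic" and "NC" always refer to $N$, also in recursive calls. Logarithms are binary unless written $\ln$.

We use the standard NC algorithms for spanning forests, shortest paths, linear systems [Csa76], maximal independent sets, and pairwise independent sample spaces [Lub86]. We need three more primitives. Appendix A derives them from the cited results.

**Fact 2.3** (Flows, from [CGGRT26]). *Consider a digraph with rewards $r_a\in\{0,1\}$ and nonnegative integer capacities $c_a$ of polylogarithmic bit length. In NC one can find an integral circulation of maximum reward, together with a polynomially bounded integer potential $p$ such that this reward equals*
$$\sum_{a=(u,v)}c_a\max\{0,\ r_a+p(u)-p(v)\}.$$
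*In particular, maximum flows and minimum cuts with such capacities are in NC.*

**Fact 2.4** (Avoiding cancellation, from [NN93]). *Given an integer matrix, one can find in NC a $0/1$ vector that has nonzero inner product with at least a third of the nonzero rows.*

**Fact 2.5** (Ball carving [RG20]). *Given a graph on $Q$ vertices and a polylogarithmic $1/\varepsilon$, one can find in NC disjoint, pairwise non-adjacent clusters that cover all but $\varepsilon Q$ vertices. Any two vertices of one cluster are at distance $O(\varepsilon^{-1}\log^3(2Q))$ in the graph.*

## 3 Overview of Our Approach

We scale the given point to an integer vector $x$ in which every odd cut has capacity at least $W$. Adding alternating signs around a closed even walk preserves all degrees. We call such a vector a *direction*. A graph with at least $1.1$ edges per vertex has many short directions with disjoint supports.

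### 3.1 Blocking many directions (Sections 5.1–5.4)

Our goal is to move $x$ until half of the directions are blocked, meaning that each of them changes some constraint whose slack is tiny. We measure progress by a *certificate*, which is a sum of constraints that is changed by most directions. We work through scales $t$ that decrease by factors of two, and keep the slack of the certificate proportional to $t$.

The key step is a dichotomy. Either many directions can be used together at a step size close to $t$, *with arbitrary signs*, or we find a better certificate. In the first case we choose the signs that reduce the slack of the current certificate. Either outcome is substantial progress.

The dichotomy has three ingredients.

1. The odd cuts of capacity at most $3W/2$ may be exponentially many, but they are covered by polynomially many families of ordinary source-sink cuts.
2. Within one family, the slack of a cut is its capacity in a residual digraph. A cut-matching game either shows that almost all directions are safe for this family or returns a certificate.
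3. The families may disagree about which directions are safe. A logarithmic number of rounds reconciles them, or combines their certificates into one.

### 3.2 Contraction and expansion (Sections 5.5–5.8 and 6)

A blocked direction has an edge of tiny weight or an edge inside a nearly tight odd set. We delete the light edges, uncross the sets, and contract them. This removes an $\Omega(1/\log N)$ fraction of the edges, unless we find a tight set that splits the graph evenly.

We solve the contracted graph and the inside of each set in parallel. The two solutions may disagree on which vertex of the set is matched to the outside. One augmenting path repairs this, and we show how to find it in NC. Each level of recursion loses a polynomial factor in precision, so polylogarithmically many bits suffice.

### 3.3 Comparison with [AV20a, AV20b]

Those algorithms use their weighted oracle for two purposes. It blocks the walks, by selecting the face that minimizes a suitable weight function. It also lets them restart inside an odd set after one vertex has been removed.

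A feasible point provides neither ability directly. We replace the first use by the dichotomy above. We replace the second by recursing on a contraction, where our point remains feasible, and repairing afterwards.

## 4 Algorithms

### 4.1 Basic objects

**Definition 4.1** (Cover and instance). A *$W$-cover* of $G$ is a vector $x\in\mathbb Z_{\ge0}^E$ with $x(\delta(X))\ge W$ for every odd $X$. An *instance* is a triple $(G,x,W)$, where $G$ has an even number $n$ of vertices and $m\le N-n$ edges, $W$ is a positive integer, and $x$ is a $W$-cover. Its *excess* is $x(E)-nW/2$.

All entries of $x$, all values of $W$, and all scales will have $O(\log^3N)$ bits.

**Definition 4.2** (Direction). A *direction* is a nonzero $y\in\mathbb Z^E$ with $\|y\|_1\le L$ and $y(\delta(v))=0$ for every vertex $v$. Here $L=\Theta(\log N)$ is fixed in the proof of Lemma 4.5. Directions are *disjoint* if their supports are.

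**Definition 4.3** (Constraint and certificate). A *constraint* is one of the following:

- an edge $e$, with linear form $z\mapsto z_e$ and slack $x_e$;
- an odd set $X$, with linear form $z\mapsto z(\delta(X))$ and slack $x(\delta(X))-W$.

A *certificate* $\ell$ is a multiset of constraints. We write $\ell(z)$ for the sum of their forms and $\mathrm{sl}_x(\ell)$ for the sum of their slacks. A constraint or certificate *hits* $y$ if its form is nonzero at $y$.

If $x$ is a $W$-cover, all slacks are nonnegative. Also $\mathrm{sl}_{x+h}(\ell)=\mathrm{sl}_x(\ell)+\ell(h)$. By integrality, $|\ell(y)|\ge1$ whenever $\ell$ hits a direction $y$.

**Definition 4.4** (Tight sets and used edges). For a family $\mathcal F$ of odd sets, let $\mathcal M(\mathcal F)$ be the set of perfect matchings with exactly one edge in $\delta(X)$ for each $X\in\mathcal F$. Suppose it is nonempty. A set $Y$ is *tight* if every matching in $\mathcal M(\mathcal F)$ has exactly one edge in $\delta(Y)$. An edge is *used* if it belongs to some matching in $\mathcal M(\mathcal F)$.

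Tight sets are odd. Singletons and complements of tight sets are tight. The algorithm never computes $\mathcal M(\mathcal F)$.

A partition of $V$ is *fine* if every part has at most $n/4$ vertices. It is *balanced* if one part has size in $(n/4,n/2]$ and all other parts are singletons.

### 4.2 Subroutines

Every procedure below runs in NC.

**Lemma 4.5** (Find-Directions). *If $m\ge1.1n$, one can find at least $m/(50L)$ disjoint directions.*

**Lemma 4.6** (Move-or-Certify). *There is a polylogarithmic integer $\alpha$ with the following property. Given an instance, a nonempty set $A$ of disjoint directions, and a positive multiple $t$ of $\alpha$, one can find one of the following:*

- *(a) a set $S\subseteq A$ with $|S|\ge|A|/4$ such that $x+\frac t\alpha\sum_{y\in S}\sigma_y\,y$ is a $W$-cover for all signs $\sigma_y\in\{-1,1\}$;*
- *(b) a certificate of slack at most $\alpha t|A|$ that hits at least $|A|/\alpha$ members of $A$.*

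**Lemma 4.7** (Block). *Given an instance and $q\ge1$ disjoint directions, one can find a $W$-cover $x'$ with $x'(E)=x(E)$, and a certificate $\ell$ with $\mathrm{sl}_{x'}(\ell)\le N^2$ that hits at least $q/2$ of the directions.*

**Lemma 4.8** (Uncross). *Let $n>12$ and $\mathcal M(\mathcal F)\ne\emptyset$. Given $\mathcal F$, one can find a partition of $V$ into tight sets that is balanced or fine. In the fine case the following also holds: every direction that is supported on used edges and hit by a set of $\mathcal F$ has a support edge inside some part.*

**Lemma 4.9** (Shrink-Sparse). *Suppose that $n>12$, $m<1.1n$, and $G$ has a perfect matching. One can find a partition of $V$ into sets that are tight for $\mathcal F=\emptyset$. It is either balanced, or fine with at most $11n/12$ parts.*

**Lemma 4.10** (Augment). *Given a graph that has a perfect matching, and a matching that misses exactly two vertices, one can find a perfect matching.*

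### 4.3 Procedure Round

The parameter $\Delta\ge N^2$ is an upper bound on the excess.

> **Algorithm 1: Round$(G,x,W,\Delta)$**
>
> 1. If $n\le12$, return a perfect matching found by exhaustive search.
> 2. If $m<1.1n$, set $\mathcal F=\emptyset$ and get a partition $\mathcal R$ from Shrink-Sparse.
> 3. Otherwise, run Find-Directions and then Block, and replace $x$ by the new cover. For every direction hit by some odd set of the returned certificate, put one such set into $\mathcal F$. Get $\mathcal R$ from Uncross.
> 4. Set $\theta=N^2\Delta$. Let $G^-$ be $G$ without the edges that have $x_e\le\theta$.
> 5. In parallel, call Round on the following graphs, with the restriction of $x$ and parameters $W-N\theta$ and $N^4\Delta$:
>    - the *outer graph*, which is $G^-$ with every part of $\mathcal R$ contracted;
>    - for each non-singleton $R\in\mathcal R$, the *inner graph*, which is $G^-$ with $V\setminus R$ contracted.
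> 6. For each non-singleton $R$ in parallel, let $v\in R$ be the vertex covered by the outer matching. Restrict the inner matching to $G[R]-v$. If it is not perfect there, apply Augment in $G[R]-v$.
> 7. Return the union of the outer matching and the matchings from step 6.

### 4.4 Procedure Block

Set
$$k=\lceil\log x(E)\rceil+1,\qquad \eta=\frac1{4k},\qquad r=\lceil\alpha\ln(1/\eta)\rceil,\qquad b=\lceil r/\eta\rceil .$$

> **Algorithm 2: Block**
>
> 1. Let $\ell$ consist of one support edge from each of the $q$ directions.
> 2. For each scale $t=2^k\alpha,\ 2^{k-1}\alpha,\ \dots,\ 2\alpha$:
>    - (i) Let $A$ be the set of directions hit by $\ell$. Start an empty list of certificates.
>    - (ii) While $|A|>\eta q$, call Move-or-Certify on $A$ and $t$.
>      - In case (a), set $x\gets x-\frac t\alpha\sum_{y\in S}\operatorname{sign}(\ell(y))\,y$ and go back to (i).
>      - In case (b), append the certificate to the list and remove from $A$ the directions it hits.
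>    - (iii) Replace $\ell$ by a sum of the listed certificates with multipliers in $\{1,\dots,b\}$. Choose the multipliers one at a time, each maximizing the number of directions hit by the partial sum.
> 3. Return $x$ and $\ell$.

## 5 Correctness of the Subroutines

The main work is the proof of Lemma 4.6. It rests on two lemmas, which we state here and prove in Sections 5.2 and 5.3.

A *pattern* is a partition of $V$ into *nodes*: an odd set called the source, an odd set called the sink, and sets of size two. A set $X$ *follows* the pattern if it is a union of nodes that includes the source and excludes the sink. Every such $X$ is odd.

**Lemma 5.1** (Few patterns suffice). *Given an instance, one can find in NC polynomially many patterns such that every odd $X$ with $x(\delta(X))\le3W/2$ follows one of them.*

In a digraph with capacities $c$, let $c^+(X)$ be the total capacity of the arcs leaving $X$. A *demand* is an integer vector on the vertices whose entries sum to zero.

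**Lemma 5.2** (Cut condition or obstruction). *Let $L'$ and $1/\varepsilon$ be polylogarithmic. There is a polylogarithmic $\alpha_1\ge1$ with the following property. Suppose we are given a digraph with nonnegative integer capacities, an integer $t\ge1$, and demands $d_1,\dots,d_q$ with $\|d_i\|_1\le L'$. Suppose all numbers have polylogarithmic bit length. Then in NC one can find one of the following:*

- *(a) a set $S$ of at least $(1-\varepsilon)q$ indices such that $t\sum_{i\in S}|d_i(X)|\le\alpha_1c^+(X)$ for every vertex set $X$;*
- *(b) a multiset $\mathcal X$ of polynomially many vertex sets with $\sum_{X\in\mathcal X}c^+(X)\le L'tq$, such that $\sum_{X\in\mathcal X}d_i(X)\ne0$ for at least $q/\alpha_1$ indices $i$.*

### 5.1 A safe move or a certificate (Proof of Lemma 4.6)

Let $P$ be a power of two, polynomial in $N$, that bounds the number of patterns in Lemma 5.1. Set $\varepsilon=1/(16(1+\log P))$. Let $\alpha_1$ be given by Lemma 5.2 for this $\varepsilon$ and $L'=2L$. Put
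$$\kappa=4L\alpha_1,\qquad \beta=\frac{\varepsilon}{16\alpha_1},\qquad \alpha=\left\lceil\frac{6L}{\beta}\right\rceil .$$
Then $\alpha\ge\kappa$ and $\alpha\ge2\alpha_1(1+\log P)$.

**Light edges.** Suppose at least half of the directions have a support edge with $x_e<\kappa t$. Take one such edge from each. The supports are disjoint, so this certificate hits all of these directions, and (b) holds.

Otherwise discard those directions. There remain $q\ge|A|/2$ directions, and all their support edges satisfy $x_e\ge\kappa t$.

**One pattern.** Fix a pattern and a nonempty set $B$ of remaining directions. We show how to find one of the following:

- (a′) a set $S\subseteq B$ with $|S|\ge(1-\varepsilon)|B|$ such that every $X$ following the pattern satisfies
$$t\sum_{y\in S}|y(\delta(X))|\le2\alpha_1\big(x(\delta(X))-W\big);$$
- (b′) a certificate of slack at most $2Lt|B|$ that hits at least $|B|/(2\alpha_1)$ members of $B$.

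Contract each node of the pattern. Every source-sink cut comes from an odd set, so we can compute an integral flow $\varphi$ of value exactly $W$ under the capacities $x$. Orient every edge so that $\varphi_e\ge0$. Form the residual digraph, in which $e$ gives a forward arc of capacity $x_e-\varphi_e$ and a backward arc of capacity $x_e+\varphi_e$.

Let $X$ be a union of nodes. Then $c^+(X)$ equals $x(\delta(X))$ minus the net flow out of $X$. Hence
$$c^+(X)=x(\delta(X))-W\ \text{ if $X$ follows the pattern},\qquad c^+(X)\ge x(\delta(X))\ \text{ otherwise}.\tag{1}$$
Let $\delta^-(X)$ be the set of edges oriented into $X$. For $y\in B$ define the demand $d_y=\sum_ey_e(\mathbf 1_{\mathrm{tail}(e)}-\mathbf 1_{\mathrm{head}(e)})$, which has norm at most $2L$. Then
$$y(\delta(X))=d_y(X)+2y(\delta^-(X)),\qquad x(\delta^-(X))\le c^+(X).\tag{2}$$
In particular, $\delta^-(X)$ contains at most $c^+(X)/(\kappa t)$ support edges.

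Apply Lemma 5.2 to these demands. Suppose it returns (a). By (2) and disjointness,
$$t\sum_{y\in S}|y(\delta(X))|\le\Big(\alpha_1+\frac{2L}{\kappa}\Big)c^+(X)\le2\alpha_1c^+(X).$$
Together with (1), this gives (a′).

Suppose it returns a multiset $\mathcal X$. For each $X\in\mathcal X$, take the constraint $X$ if it follows the pattern, and otherwise take all edges of $\delta(X)$. The resulting certificate has form $z\mapsto\sum_{X\in\mathcal X}z(\delta(X))$. By (1), its slack is at most $2Lt|B|$.

At most $2L|B|/\kappa=|B|/(2\alpha_1)$ members of $B$ have a support edge in some $\delta^-(X)$ with $X\in\mathcal X$. On every other member $y$, the form equals $\sum_Xd_y(X)$ by (2). This gives (b′).

**All patterns.** Each direction $y$ keeps a set $J_y$ of patterns that it has not yet passed. Initially $J_y$ contains all patterns. We run one round for each $D=P,P/2,\dots,1$. At the start of a round, every surviving direction has $|J_y|\le D$.

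For each pattern $j$, let $B_j$ be the set of survivors $y$ with $j\in J_y$. Then $\sum_j|B_j|\le qD$. Run the one-pattern procedure on all nonempty sets $B_j$ in parallel. Let $\mathcal C$ be the set of patterns $j$ that return a certificate $\ell_j$.

*Case 1: $\sum_{j\in\mathcal C}|B_j|>\varepsilon qD$.* We construct outcome (b). For a survivor $y$, let $k_y\le D$ be the number of $j\in\mathcal C\cap J_y$ such that $\ell_j$ hits $y$. By (b′), $\sum_yk_y\ge\varepsilon qD/(2\alpha_1)$.

Select each $j\in\mathcal C$ with probability $1/(2D)$, pairwise independently. The probability that some selected certificate hits $y$ is at least
$$\frac{k_y}{2D}-\binom{k_y}2\frac1{4D^2}\ge\frac{k_y}{4D}.$$
So the number of such survivors has expectation at least $2\beta q$. It never exceeds $q$, so it is at least $\beta q$ with probability at least $\beta$.

The total slack of the selected certificates has expectation at most $Ltq$. It therefore exceeds $2Ltq/\beta$ with probability at most $\beta/2$. Some point of the sample space meets both bounds, and we find it by testing all points in parallel.

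Apply Fact 2.4 to the matrix $(\ell_j(y))$, whose columns are the selected certificates. It gives a sum of some of them that hits at least $\beta q/3\ge|A|/\alpha$ directions. Its slack is at most $2Ltq/\beta\le\alpha t|A|$. We return it.

*Case 2: otherwise.* For each $j$ that returned a set as in (a′), remove $j$ from $J_y$ for every $y$ in that set. Now $\sum_y|J_y|\le2\varepsilon qD$, the sum being over survivors. Discard the at most $4\varepsilon q$ directions with $|J_y|>D/2$, and go to the next round.

**The safe set.** Suppose Case 1 never occurs. At most $q/4$ directions are discarded in all rounds together. So the set $S$ of survivors has size at least $|A|/4$, and each survivor ends with $J_y=\emptyset$. For each pattern, $S$ is thus covered by at most $1+\log P$ sets that satisfy (a′).

Let $h=\frac t\alpha\sum_{y\in S}\sigma_yy$ for arbitrary signs. This is an integer vector. On support edges, $|h_e|\le Lt\le x_e/3$. Hence $x+h\ge0$, and every cut of capacity above $3W/2$ keeps capacity at least $W$. Every other odd set $X$ follows a pattern, so
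$$|h(\delta(X))|\le\frac{2\alpha_1(1+\log P)}{\alpha}\big(x(\delta(X))-W\big)\le x(\delta(X))-W.$$
Thus $x+h$ is a $W$-cover, and (a) holds. ∎

### 5.2 Few patterns suffice (Proof of Lemma 5.1)

Compute $\lambda(u,v)$ for all pairs of vertices. For each threshold $\tau$, the relation "$u=v$ or $\lambda(u,v)\ge\tau$" is an equivalence.

The classes for $\tau=W$ have even size. Indeed, they are the components left after deleting all edges of value below $W$ from a Gomory–Hu tree [GH61]. Since $x$ is a $W$-cover, each deleted edge defines a cut with two even sides. So each class is obtained from $V$ by removing disjoint even sets.

Split each of these classes arbitrarily into *pairs*. Any cut that splits a pair has capacity at least $W$. Call the classes for $\tau=W/2$ *coarse*. Each coarse class is a union of pairs.

We claim that a set $X$ with $x(\delta(X))\le3W/2$ splits pairs in at most one coarse class. Suppose it splits two pairs in different coarse classes. Some set $Y$ with $x(\delta(Y))<W/2$ contains the first pair and avoids the second. Each of the four regions cut out by $X$ and $Y$ then splits a pair. Summing the capacities of their cuts gives
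$$4W\le2x(\delta(X))+2x(\delta(Y))<4W,$$
a contradiction.

An odd $X$ splits at least one pair. So if $x(\delta(X))\le3W/2$, there is a coarse class $K$ such that $X$ splits no pair outside $K$, and $X\cap K$ is odd. Then $X$ follows the pattern with source $X\cap K$, sink $K\setminus X$, and the pairs outside $K$ as its other nodes.

It remains to list the possible sources. For $K'\subseteq K$, let
$$\mathcal S(K')=\{X\cap K' : X\subseteq V,\ x(\delta(X))\le3W/2\}.$$
By Fact 2.2, $|\mathcal S(K')|\le|\mathcal S(K)|=O(|K|^6)$. Membership in $\mathcal S(K')$ is decided by one minimum cut computation. To compute $\mathcal S(K')$, split $K'$ into halves, compute their two lists in parallel, and test every union of one set from each list. This takes $O(\log n)$ levels. Output one pattern for each coarse class $K$ and each odd member of $\mathcal S(K)$. ∎

### 5.3 A cut-matching game for demands (Proof of Lemma 5.2)

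Represent $d_i$ by $\|d_i\|_1$ *tokens*. At vertex $v$ it has $|d_i(v)|$ tokens, each with the sign of $d_i(v)$. Write $s(u)$ for the sign of token $u$, and write $u\in X$ if its vertex lies in $X$. There are $Q\le L'q$ tokens. If $Q=0$, outcome (a) is immediate.

Each token $u$ holds a probability distribution $F_u$ on the tokens. Initially $F_u$ is the point mass at $u$. Let $\rho\ge1$ be a polylogarithmic upper bound on the distances in Fact 2.5 for the parameter $\varepsilon/(2L')$. Set $\gamma=1/(L'\rho)$.

**One round.** Join tokens $u$ and $v$ if $\|F_u-F_v\|_1\le\gamma$, and apply Fact 2.5 to this graph. The distributions of two tokens in one cluster are within distance $1/L'$. Those of tokens in different clusters are more than $\gamma$ apart.

At most $\varepsilon q/2$ demands have an unclustered token. Call any other demand *settled* if its signs sum to zero in every cluster, and *unsettled* if not. If at most $\varepsilon q/2$ demands are unsettled, stop and return the settled ones as $S$. We verify (a) at the end.

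Otherwise, Fact 2.4 gives a $0/1$ labeling $\chi$ of the clusters and a set $B$ of at least $\varepsilon q/6$ unsettled demands, each of which has $\sum_us(u)\chi(u)\ne0$. Here the sum is over the tokens of the demand, and a token inherits the label of its cluster. Negating a demand affects neither (a) nor (b), so we may assume that each of these sums is at least $1$. Let $Q_B$ be the number of tokens of $B$.

Build a network from two copies of the digraph, with zero rewards. Let $v^1$ and $v^2$ be the copies of vertex $v$. For each token of $B$ at $v$, add an arc of capacity $t$ and reward $1$. This arc is $(v^2,v^1)$ for a positive token and $(v^1,v^2)$ for a negative token.

Apply Fact 2.3. Let $a(u)$ be the flow on the arc of token $u$. Let $p_1$ and $p_2$ be the potentials on the two copies, and put $\psi=p_1-p_2$. With sums over the tokens of $B$,
$$\sum_ua(u)=\operatorname{cost}(p_1)+\operatorname{cost}(p_2)+t\sum_u\big(1-\min\{1,s(u)\psi(u)\}\big),\tag{3}$$
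where $\operatorname{cost}(p)=\sum_{(v,w)}c_{vw}\max\{0,p(v)-p(w)\}$.

*Case 1: $\sum_ua(u)\le t(Q_B-|B|/2)$.* By (3), $\sum_u\min\{1,s(u)\psi(u)\}\ge|B|/2$. Each demand contributes at most $L'$ to this sum, and a demand with $d_i\cdot\psi=0$ contributes at most $0$. So at least $|B|/(2L')$ demands have $d_i\cdot\psi\ne0$.

Hence one $p\in\{p_1,p_2\}$ has $d_i\cdot p\ne0$ for at least $\varepsilon q/(24L')$ demands. By (3), $\operatorname{cost}(p)\le tQ_B\le L'tq$. Let $\mathcal X$ consist of the level sets $\{v:p(v)\ge j\}$ for the integers $j$ with $\min p<j\le\max p$. Then $\sum_Xc^+(X)=\operatorname{cost}(p)$ and $\sum_Xd_i(X)=d_i\cdot p$. This is outcome (b), and we stop.

*Case 2: otherwise.* In the first copy, flow enters at positive tokens and leaves at negative tokens. We decompose it as follows. Start mass $a(u)$ at the vertex of each positive token $u$. At every vertex, let the mass split among the outgoing arcs in proportion to their flows. It stops when it takes the arc of a negative token.

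By induction on the number of steps, the total traffic on an arc never exceeds its flow. So all mass eventually stops. The total flows on positive and negative token arcs are equal, so each negative token $v$ receives exactly $a(v)$.

Let $t\mu_{uv}$ be the mass that goes from $u$ to $v$. These numbers are found by solving a linear system. Set $\mu_{vu}=\mu_{uv}$, and let all other entries be zero. Every row of $\mu$ has sum at most $1$. Update all distributions simultaneously, and start the next round:
$$F_u\gets\Big(1-\sum_v\mu_{uv}\Big)F_u+\sum_v\mu_{uv}\frac{F_u+F_v}2.\tag{4}$$

**The number of rounds.** In Case 2 we have $\sum_u(1-a(u)/t)<|B|/2$. Therefore
$$\sum_{u\text{ positive}}\ \sum_{v\text{ negative}}\mu_{uv}\big(\chi(u)-\chi(v)\big)=\sum_us(u)\chi(u)\frac{a(u)}t\ge\frac{|B|}2 .$$
So the pairs of tokens in different clusters have $\mu$-weight at least $\varepsilon q/12$.

Let $H$ denote entropy in nats. Pinsker's inequality gives
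$$2H\Big(\frac{F_u+F_v}2\Big)-H(F_u)-H(F_v)\ge\frac14\|F_u-F_v\|_1^2 .$$
By concavity of $H$, update (4) raises $\sum_uH(F_u)$ by at least $\gamma^2\varepsilon q/48$. This sum lies between $0$ and $Q\ln Q$. Hence the number of updates is at most $48L'\ln(L'q)/(\varepsilon\gamma^2)$, which is bounded by a polylogarithmic $T$.

Each update multiplies the matrix of distributions by a rational matrix of polynomial bit length. So all numbers keep polynomial bit length, and the procedure is in NC.

**The cut condition.** Fix a vertex set $X$ and one update. Let $\mu^+$ be the weight of the pairs whose positive token is in $X$ and whose negative token is not. Let $\mu^-$ be the weight of the pairs split the other way.

The mass counted by $\mu^+$ leaves $X$ in the first copy, so $t\mu^+\le c^+(X)$. Moreover,
$$t(\mu^--\mu^+)=-\sum_{u\in X}s(u)a(u).$$
The right side is the net flow out of $X$ along arcs of the second copy, so it is at most $c^+(X)$. Thus $\mu^++\mu^-\le3c^+(X)/t$.

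Define $\operatorname{err}(u)=|\mathbf 1[u\in X]-F_u(X)|$. Initially all errors are zero. By the triangle inequality and the symmetry of $\mu$, update (4) raises $\sum_u\operatorname{err}(u)$ by at most $\mu^++\mu^-$. So at termination,
$$\sum_u\operatorname{err}(u)\le3Tc^+(X)/t .$$

The tokens of a settled demand can be grouped into at most $L'/2$ pairs, each with opposite signs and within one cluster. Hence $\|\sum_us(u)F_u\|_1\le1/2$, the sum being over its tokens. It follows that
$$|d_i(X)|\le\frac12+\sum_{u\text{ of }d_i}\operatorname{err}(u).$$
Since $d_i(X)$ is an integer, this implies $|d_i(X)|\le2\sum_{u\text{ of }d_i}\operatorname{err}(u)$. Summing over $S$ gives $t\sum_{i\in S}|d_i(X)|\le6Tc^+(X)$.

The lemma holds with $\alpha_1=\max\{6T,\,24L'/\varepsilon\}$. ∎

### 5.4 Half of the directions become blocked (Proof of Lemma 4.7)

Let $\Lambda=2rb\alpha$. We show that $\mathrm{sl}_x(\ell)\le\Lambda tq$ at the start of scale $t$, and that each scale reduces the number of hit directions by at most $2\eta q$. Initially $\ell$ hits all directions, and its slack is at most $x(E)\le t$.

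Fix a scale. By Lemma 4.6, every move keeps $x$ a $W$-cover. It also preserves $x(E)$, because $y(E)=0$ for every direction. A move reduces $\mathrm{sl}_x(\ell)$ by
$$\frac t\alpha\sum_{y\in S}|\ell(y)|\ge\frac{t\eta q}{4\alpha}.$$
The slack stays nonnegative, so the scale has at most $4\alpha\Lambda/\eta$ moves.

Each listed certificate removes at least a $1/\alpha$ fraction of $A$. So the list never has more than $r$ members, and the scale makes polylogarithmically many calls.

At step (iii), all listed certificates were computed for the current $x$. All but $\eta q$ of the directions hit by $\ell$ are hit by at least one of them.

Consider adding one certificate to the partial sum. A direction hit by either of the two is missed by their combination for at most one value of the multiplier. So the best multiplier loses at most $q/b$ such directions, and the total loss is at most $rq/b\le\eta q$. The new certificate has slack at most $rb\alpha tq=\Lambda(t/2)q$. This proves both claims.

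After the $k$ scales, at least $q-2k\eta q=q/2$ directions are hit. The slack is at most $\Lambda\alpha q$. This is at most $N^2$, since $q\le N$ and $\Lambda\alpha$ is polylogarithmic. ∎

### 5.5 Many short directions (Proof of Lemma 4.5)

We first show that a nonempty graph on at most $N$ vertices, with at least $1.05$ edges per vertex, has a closed even walk of length $O(\log N)$ whose alternating sum of edges is nonzero.

Take a minimal nonempty subgraph with at least $1.05$ edges per vertex. It is connected, has minimum degree at least two, and is not a cycle. It has no path of $20$ degree-two vertices, because deleting them would remove only $21$ edges.

Suppress the degree-two vertices, keeping any loops. The result has minimum degree at least three. A breadth-first search to depth $\lceil\log N\rceil+3$ meets at least two non-tree edges. Otherwise one of the branches at the root would contain a complete binary tree with more than $N$ vertices.

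So the original graph has a connected subgraph with $O(\log N)$ edges and two independent cycles. This subgraph contains an even cycle, or two edge-disjoint odd cycles joined by a possibly trivial path. In the second case, traverse each cycle once and the path twice. Either way we get the required walk. Let $L=\Theta(\log N)$ bound its length.

Now split each vertex of $G$ into as few copies as possible of degree at most $100$. The split graph has $n'\le n+m/50<0.93m$ vertices. It has polynomially many closed even walks of length at most $L$. Their nonzero alternating sums are directions of $G$.

Use a maximal independent set computation to choose a maximal disjoint family of these directions. If their supports covered fewer than $m/50$ edges, then more than $0.98m>1.05n'$ edges would remain, and these would contain another such direction. So the family has at least $m/(50L)$ members. ∎

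### 5.6 Uncrossing tight sets (Proof of Lemma 4.8)

We follow the divide-and-conquer method of [AV20a] and prove the form we need. In this section $y$ is any direction supported on used edges.

**Two sets.** Let $X$ and $R$ be tight, with $X\cap R$ odd. Then $X\cup R$ is odd too. Let $E'$ be the set of edges between $X\setminus R$ and $R\setminus X$. We have
$$\mathbf 1_{\delta(X)}+\mathbf 1_{\delta(R)}=\mathbf 1_{\delta(X\cap R)}+\mathbf 1_{\delta(X\cup R)}+2\cdot\mathbf 1_{E'} .$$
Evaluate this on a matching of $\mathcal M(\mathcal F)$. The left side is $2$, and each odd cut on the right contributes at least $1$. So $X\cap R$ and $X\cup R$ are tight, and no edge of $E'$ is used. Hence
$$y(\delta(X))+y(\delta(R))=y(\delta(X\cap R))+y(\delta(X\cup R)).$$
If $X\cap R$ is even, apply this to $X$ and $V\setminus R$. We get the same conclusions with $X\setminus R$ and $R\setminus X$ in place of $X\cap R$ and $X\cup R$.

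Define $X*R$ to be $X\cup R$ if $X\cap R$ is odd, and $X\setminus R$ otherwise. It is tight. Say that $y$ is *null on* $R$ if $y(\delta(Y))=0$ for every tight $Y\subseteq R$. The identities above give:
$$\text{if $y$ is null on $R$, then }\ y(\delta(X*R))=y(\delta(X)).\tag{5}$$

We claim that if $y$ is null on $R$ and on $X*R$, then it is null on $X$. This is clear when $X*R=X\cup R$. Suppose $X*R=X\setminus R$, and let $Y\subseteq X$ be tight.

- If $Y\cap R$ is even, then $Y*R\subseteq X\setminus R$, and (5) gives $y(\delta(Y))=0$.
- If $Y\cap R$ is odd, then $Y*R=Y\cup R$ meets $X\setminus R$ in the even set $Y\setminus R$. So $(Y*R)*(X\setminus R)=R$. Two applications of (5) give $y(\delta(Y))=y(\delta(R))=0$.

**Projection.** Let $\mathcal R$ be a partition into tight sets, and let $X$ be tight. Let $X^{\mathcal R}$ be the union of the parts that meet $X$ in an odd set. It arises from $X$ by applying $*R$ for each $R\in\mathcal R$ in turn. So it is tight, and the claim gives:
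$$\text{if $y$ is null on $X^{\mathcal R}$ and on all parts of $\mathcal R$, then $y$ is null on $X$.}\tag{6}$$

**Merging two partitions.** Let $\mathcal R$ and $\mathcal B$ be partitions into tight sets. Form a bipartite graph $\Gamma$ that joins $R\in\mathcal R$ to $B\in\mathcal B$ when $R\cap B$ is odd. Every node has odd degree.

Each component of $\Gamma$ has at most one cycle. To see this, fix a matching of $\mathcal M(\mathcal F)$. Each tight set has exactly one vertex matched to the outside, which we call its base. An odd set $R\cap B$ has a vertex matched outside $R\cap B$, and this vertex is the base of $R$ or of $B$. Assign the edge $RB$ to that endpoint. No node receives two edges, so no component has more edges than nodes.

Delete one $\mathcal B$-node from each cycle. For each tree of the remaining forest, take the union of its $\mathcal R$-nodes. These unions form a partition $\mathcal R'$.

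Each union is tight. Start from one $\mathcal R$-node of the tree, and add the sets $B^{\mathcal R}$ for its $\mathcal B$-nodes in breadth-first order. Each new set meets the current union in exactly one part of $\mathcal R$, which is odd.

For each deleted node $B$, form the tight set $(B^{\mathcal R})^{\mathcal R'}$. It is a union of parts of $\mathcal R'$ from the component of $B$, so these sets are disjoint. Make each of them a single part, and call the resulting partition $\mathcal R''$.

Suppose $y$ is null on all parts of $\mathcal R''$. Then it is null on all parts of $\mathcal R'$ and of $\mathcal R$. It is also null on every $B\in\mathcal B$: apply (6) once if $B$ was kept, and twice if it was deleted.

**Sizes.** Suppose $\mathcal R$ and $\mathcal B$ are fine. The merge has three stages: the projections to $\mathcal R$, the unions along trees, and the projections to $\mathcal R'$. Each stage builds sequences of tight sets, and all their members can be listed in NC.

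Consider the first stage that produces a set of more than $n/4$ vertices, if there is one. Its sequences start from sets of size at most $n/4$, and each step adds at most $n/4$ vertices. So some member has size in $(n/4,n/2]$, and we return the corresponding balanced partition. If there is no such stage, $\mathcal R''$ is fine.

**The procedure.** If $\mathcal F$ is empty, return the partition into singletons. Otherwise replace each $X\in\mathcal F$ by its complement if that is smaller. If some set now has more than $n/4$ vertices, return its balanced partition. If not, complete each set to a fine partition by singletons, and merge these partitions along a balanced binary tree.

Suppose the final partition is fine, and let $y$ be hit by some $X\in\mathcal F$. Then $y$ is not null on $X$. By the property of merging, $y$ is not null on some final part $R$. So $y(\delta(Y))\ne0$ for some $Y\subseteq R$.

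Summing $y(\delta(v))=0$ over $v\in Y$ shows that $y(\delta(Y))$ is $-2$ times the sum of $y$ over the edges inside $Y$. Hence $y$ has a support edge inside $R$. ∎

### 5.7 Graphs with few edges (Proof of Lemma 4.9)

Since $m<1.1n$, at least $n/4$ vertices have degree at most two. A maximal independent set $I$ among them has size at least $n/12$.

For each $v\in I$, choose two distinct vertices $a_v,b_v\notin I$ that include all neighbors of $v$. This is possible because a graph with a perfect matching has $|V\setminus I|\ge n/2$. The triple $\{a_v,v,b_v\}$ is tight, since every perfect matching matches $v$ inside it.

Form a multigraph on $V\setminus I$ with one edge $a_vb_v$ for each $v\in I$. A perfect matching of $G$ assigns a different endpoint to each of these edges. So no component has more edges than vertices, and a spanning forest has at least $|I|/2$ edges.

For each tree of the forest, unite its triples in breadth-first order. Each new triple meets the current union in one vertex, so every partial union is tight by Section 5.6. Sizes grow by two at a time. If a partial union exceeds $n/4$, the first such union gives a balanced partition.

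Otherwise the final unions, together with singletons, form a fine partition. Every forest edge reduces the number of parts by two, so there are at most $n-|I|\le11n/12$ parts. ∎

### 5.8 One augmentation (Proof of Lemma 4.10)

Let $H$ be the graph, and let the given matching $M$ miss $u$ and $v$. Add new vertices $u',v'$ and edges $uu',vv'$ to obtain a graph $H'$. Then $M_0=M\cup\{uu',vv'\}$ is a perfect matching of $H'$. Give the edges of $M_0$ weight zero, and give the other edges distinct powers of two. Denote the weights by $w$.

For a vertex set $U$, call a set $Z$ of edges outside $M_0$ *$U$-feasible* if $Z$ together with some edges of $M_0$ is a perfect matching of $H'-U$. Feasibility can be tested in NC. Different sets $Z$ have different weights.

**The procedure.** Keep a table with at most one $U$-feasible set for each $U$ of size at most $20$. Initially it holds only the empty set, stored at $U=\emptyset$.

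In each round, form all unions of at most two table entries and at most $18$ further edges. For every $U$, store the lightest $U$-feasible union, if there is one. After $O(\log N)$ rounds, read the entry for $U=\{u',v'\}$. If it exists, it yields a perfect matching of $H$. We prove that it exists.

**A dual solution.** Let $M^*$ be a lightest perfect matching of $H$. Then $M^*\triangle M$ is a single path from $u$ to $v$, since any alternating cycle could be switched back to reduce the weight.

For the analysis only, add an edge $e_0=u'v'$ of weight $-w(M^*)$. Both $M_0$ and $M_1=M^*\cup\{e_0\}$ are minimum-weight perfect matchings of $H'+e_0$. Their symmetric difference is one cycle $C$.

The dual of Edmonds' linear program has an optimal solution with laminar support [Edm65]. So there are a laminar family $\mathcal L$ of odd sets, containing all singletons, and numbers $\pi_X$ for $X\in\mathcal L$, such that:

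- $\pi_X\ge0$ unless $X$ is a singleton;
- $\sum_{X:\,e\in\delta(X)}\pi_X\le w(e)$ for every edge $e$, with equality on $M_0\cup M_1$;
- each of $M_0$ and $M_1$ has exactly one edge in $\delta(X)$, for every $X\in\mathcal L$.

Define a graph $\Gamma$ whose nodes are the edges of $C$. For each $X\in\mathcal L$, if the $M_0$-edge and the $M_1$-edge in $\delta(X)$ differ, join them. The singletons join consecutive edges of $C$.

Each set that contributes an edge to $\Gamma$ meets $C$ in an interval, and these intervals are laminar. So $\Gamma$ is a cycle with non-crossing chords, and its treewidth is at most two.

**Subsets of $M^*\setminus M$ are optimal.** Let $Z\subseteq M^*\setminus M$. Obtain $M_Z$ from $M_0$ by deleting all $\Gamma$-neighbors of $Z$ and adding $Z$. Then $M_Z$ has at most one edge in $\delta(X)$ for every $X\in\mathcal L$. In particular it is a matching. Let $U(Z)$ be the set of vertices it misses.

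Let $M'$ be any perfect matching of $H'-U(Z)$. For each $X\in\mathcal L$, the numbers $|M'\cap\delta(X)|$ and $|M_Z\cap\delta(X)|$ have the same parity. So the first is at least the second, with equality for singletons. Therefore
$$w(M')\ge\sum_X\pi_X|M'\cap\delta(X)|\ge\sum_X\pi_X|M_Z\cap\delta(X)|=w(Z).$$
Thus $Z$ is the unique lightest $U(Z)$-feasible set. If $|U(Z)|\le20$ and $Z$ is ever formed as a union, it enters the table and stays there.

**The number of rounds.** Every graph of treewidth $k$ has a rooted binary tree decomposition of logarithmic depth and width at most $3k+2$ [Bod88]. Take one for $\Gamma$, so that bags have at most nine nodes. Add a new root with an empty bag.

For a tree node $s$, let $Z_s$ consist of the edges of $M^*\setminus M$ that occur in a bag below $s$ but not in the bag of $s$. We claim that $|U(Z_s)|\le20$.

Let $a\in U(Z_s)$. Let $f$ and $g$ be the edges of $M_0$ and $M_1$ at $a$. Then $f$ is a $\Gamma$-neighbor of $Z_s$, so it occurs in the bag of $s$ or below. If $f$ is not in the bag of $s$, then its neighbor $g$ occurs in that bag or below. As $g\notin Z_s$, either $g$ is in the bag of $s$ or $g=e_0$. In every case, $a$ is an endpoint of $e_0$ or of an edge in the bag. This proves the claim.

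The set $Z_s$ is the union of the sets of the children of $s$ and at most $18$ edges from their bags. By induction on height, every $Z_s$ is in the table after $O(\log N)$ rounds. At the root, $Z_s=M^*\setminus M$ and $U(Z_s)=\{u',v'\}$. ∎

## 6 Depth, Precision, and Rounding Guarantee

It remains to analyze Algorithm 1. The following lemma converts small slacks into exactly tight sets. Its proof is in Section 6.3.

**Lemma 6.1** (From small slack to tightness). *Let $(G,x,W)$ have excess at most $\Delta$, and suppose $\theta=N^2\Delta<W$. Let $\mathcal F$ consist of at most $m$ odd sets, each of slack at most $\Delta$. Then:*

1. *$\mathcal M(\mathcal F)$ is nonempty.*
2. *Every edge with $x_e>\theta$ is used.*
3. *Delete the edges with $x_e\le\theta$, and contract any disjoint tight sets. The restriction of $x$ is a $(W-N\theta)$-cover of the resulting graph, with excess at most $N^4\Delta$.*

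### 6.1 Rounding to a perfect matching

**Theorem 6.2.** *A rational point $z$ of the perfect matching polytope can be rounded to a perfect matching in NC.*

*Proof.* Let $d=O(\log^2N)$ be the depth bound derived below. It depends only on $N$. Set $W=N^{4d+7}$ and $x_e=\lceil Wz_e\rceil$. Then $x$ is a $W$-cover of excess at most $m$. Call Round with $\Delta=N^2$.

**Precision.** A call at depth $j\le d$ has $\Delta=N^{4j+2}$ and $\theta=N^{4j+4}$. Its value of $W$ is at least $N^{4d+7}-2N^{4d+5}$, which exceeds $N\theta$. We show by induction that every such call receives an instance of excess at most $\Delta$.

Given such an instance, Lemma 6.1 with $\mathcal F=\emptyset$ shows that its graph has a perfect matching. So steps 1 and 2 apply.

In step 3, Block preserves the excess. Each constraint of its certificate has slack at most $N^2\le\Delta$, and $|\mathcal F|\le m$. So Lemma 6.1 applies to $\mathcal F$. Part 1 allows the call to Uncross. Part 3 shows that all recursive calls receive valid instances, because the parts of $\mathcal R$ and their complements are tight. All numbers have $O(\log^3N)$ bits.

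**Depth.** An inner graph has at most $n/2+1\le11n/12$ vertices. If $\mathcal R$ is balanced or comes from step 2, the outer graph also has at most $11n/12$ vertices.

In the remaining case, $\mathcal R$ is a fine partition from step 3. The certificate hits at least $m/(100L)$ disjoint directions. Let $y$ be one of them.

If $y$ has a support edge with $x_e\le\theta$, that edge is deleted. Otherwise $y$ is supported on used edges. No edge constraint of the certificate hits it, because those edges have $x_e\le N^2\le\theta$. So an odd set of the certificate hits $y$, and hence so does a set of $\mathcal F$. By Lemma 4.8, a support edge of $y$ disappears in the contraction. Thus the outer graph has at most $(1-1/(100L))m$ edges.

Neither $n$ nor $m$ ever increases. So the recursion has depth at most some $d=O(L\log N)=O(\log^2N)$.

**Processors.** The quantity "number of vertices minus two" sums to $n-2$ over the children of a call. So each level has at most $N$ calls that recurse further. Every call does NC work apart from its recursive calls.

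**The output.** Assume inductively that the recursive calls return perfect matchings. Fix a non-singleton part $R$. The outer matching has one edge $e\in\delta(R)$, with an endpoint $v\in R$.

Since $x_e>\theta$, some matching of $\mathcal M(\mathcal F)$ contains $e$. As $R$ is tight, that matching restricts to a perfect matching of $G[R]-v$. The inner matching restricts to a matching of $G[R]-v$ that misses zero or two vertices. So Lemma 4.10 applies when it is needed, and step 7 returns a perfect matching of $G$. ∎

### 6.2 The general statement (Proofs of Theorem 1.1 and Corollary 1.2)

*Proof of Theorem 1.1.* We may assume $x(E)>0$. Let $k=\lfloor x(E)\rfloor$ and $z=kx/x(E)$. The matching polytope is closed downwards, so it contains $z$.

Write $z$ as a distribution on matchings, chosen to minimize the variance of their size. All its matchings have size $k$. Otherwise it contains one matching larger than $k$ and one smaller, and exchanging an augmenting path between them reduces the variance.

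Add $n-2k$ new vertices, each adjacent to all old vertices. Give each new edge at an old vertex $v$ the value $(1-z(\delta(v)))/(n-2k)$. If $n=2k$, nothing is added. The resulting point lies in the perfect matching polytope: sample a matching from the distribution, and match the vertices it misses to the new ones by a uniformly random bijection. Theorem 6.2, with $N$ enlarged polynomially, now gives a matching of $G$ of size $k$.

If $x(E)>k$, then $G$ has a matching of size $k+1$. Add $n-2k-2$ new vertices to $G$, each adjacent to all old vertices. This graph has a perfect matching, and our matching extends to one that misses exactly two vertices. Lemma 4.10 yields a matching of $G$ of size $k+1$. ∎

*Proof of Corollary 1.2.* For item 1, the vector $z_e=1-\mathrm{pm}(G-e)/\mathrm{pm}(G)$ is the average of all perfect matchings. The estimates give numbers $\tilde z_e$ with $|\tilde z_e-z_e|\le1/(4m)$. Put $x_e=\max\{0,\tilde z_e-1/(4m)\}$. Then $0\le x\le z$, so $x$ lies in the matching polytope, and $x(E)\ge n/2-1/2$. Theorem 1.1 returns a perfect matching.

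For item 2, the vector with all entries $1/r$ satisfies Edmonds' conditions. In an $r$-regular graph, $|\delta(X)|\equiv r\pmod2$ for every odd $X$. So an $(r-1)$-edge-connected $r$-regular graph of even order is an $r$-graph.

For item 3, Theorem 1.1 turns such a point into a maximum matching. Conversely, a maximum matching is itself such a point. ∎

### 6.3 From small slack to tightness (Proof of Lemma 6.1)

By Fact 2.1, there is a random $V$-join $J$ with $W\cdot\mathbb E[\mathbf 1_J]\le x$. We always have $|J|\ge n/2$, with equality exactly when $J$ is a perfect matching. Since $\mathbb E|J|\le n/2+\Delta/W$, the probability that $J$ is not a perfect matching is at most $\Delta/W$.

Similarly, each $X\in\mathcal F$ has $|J\cap\delta(X)|\ge1$, and the inequality is strict with probability at most $\Delta/W$. Therefore
$$\Pr[J\notin\mathcal M(\mathcal F)]\le\frac{(m+1)\Delta}{W}<1 .$$
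This proves part 1.

Let $x^\circ=W\cdot\mathbb E\big[\mathbf 1_J\cdot\mathbf 1[J\in\mathcal M(\mathcal F)]\big]$. Then $0\le x^\circ\le x$, and
$$x(E)-x^\circ(E)\le\Delta+\frac n2(m+1)\Delta\le\theta .$$
So $x_e>\theta$ implies $x^\circ_e>0$. This proves part 2.

For part 3, deleting the light edges lowers each cut by at most $N\theta$. Tight sets are odd, so an odd set of the contracted graph corresponds to an odd set of $G$. Hence we obtain a $(W-N\theta)$-cover.

Let the contracted graph have $n'$ vertices. Each matching in $\mathcal M(\mathcal F)$ has exactly $n'/2$ edges that do not lie inside a contracted set. So $n'$ is even, and the remaining edges have $x^\circ$-weight at most $n'W/2$. Their $x$-weight is at most $n'W/2+\theta$. The new excess is therefore at most
$$\theta+\frac{n'N\theta}2\le N^2\theta=N^4\Delta .\qquad∎$$

## A Proofs of Facts 2.3–2.5

**Fact 2.3.** Theorem 1.1 of [CGGRT26] states that a maximum-weight perfect matching of a bipartite graph with polynomially bounded weights can be found in NC.

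First suppose that capacities are polynomially bounded, and allow rewards in $\{-1,0,1\}$. Split every arc into unit arcs, and create a left and a right copy of each unit arc. Join the two copies of $a$ with weight $0$. Whenever the head of $a$ is the tail of $a'$, join the left copy of $a$ to the right copy of $a'$ with weight $r_a$. Every perfect matching gives an integral circulation whose reward is its weight, and every integral circulation arises in this way.

For larger capacities, reveal their bits one at a time, starting with the most significant. Twice the previous optimum is optimal for the doubled capacities. The new bit raises each capacity by at most one.

Decompose the difference between a new optimum and the doubled circulation into unit cycles that agree with it in sign. For each arc whose extra unit is used, keep one cycle through that arc. The other cycles together are feasible for the doubled capacities, so their total reward is at most zero and they can be dropped. It therefore suffices to optimize in the residual network with all capacities truncated at the number of arcs.

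Finally, give each arc of the last residual network the negative of its reward as its length. There is no negative cycle. Let $-p$ be the distances from a new source joined to all vertices by arcs of length zero. Complementary slackness gives the stated formula.

**Fact 2.4.** Divide each nonzero row by the largest power of two that divides all its entries. The row is then nonzero modulo two. A small-bias space [NN93] is a polynomial-size family of $0/1$ vectors, constructible in NC, in which at least a third of the vectors have odd inner product with any given such row. Test all its vectors and take the best one.

**Fact 2.5.** We recall the algorithm of [RG20] to make the dependence on $\varepsilon$ explicit. Each vertex starts as its own cluster, with a distinct label of $k=\lceil\log(2Q)\rceil$ bits. In phase $j$, a cluster is blue or red according to bit $j$ of its label.

In each step of the phase, every red vertex adjacent to a blue cluster proposes to one such cluster. A blue cluster absorbs its proposers if their number is at least $\varepsilon/k$ times its size. Otherwise it deletes them, and it has no red neighbor for the rest of the phase.

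A phase ends after $O(k^2/\varepsilon)$ steps and deletes at most $\varepsilon Q/k$ vertices. After phase $j$, the labels of adjacent surviving vertices agree in their first $j$ bits. So the final clusters are pairwise non-adjacent. In each step, the distance from a cluster's original vertex to its farthest member grows by at most one. Each step is in NC, and there are $O(k^3/\varepsilon)$ steps in total.
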